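\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[The convex envelope beyond $C^{1,1}$]{The convex envelope of boundary data beyond $C^{1,1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oberman and Silvestre proved that the convex envelope of $C^{1,\alpha}$ data on a sphere is $C^{1,\alpha}$ inside the ball. In the H\"older scale nothing better than $C^{1,1}$ is true.
Our main result goes past this limit. For smooth data on a smooth convex domain in $\R^n$, the envelope is locally in $W^{s,p}$ for every $s<2+1/p$, and it has Taylor expansions of all orders outside a set of Hausdorff dimension at most $n-1$. Both bounds are optimal.
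We also show that (i) the Hessian has locally bounded variation when $n=2$, and need not when $n\ge3$, and (ii) the $C^{1,\alpha}$ theorem holds on a domain, convex or not, exactly when a simple tangency condition is met.
\end{abstract}

\maketitle

\section{Introduction}
This article concerns the convex envelope of a function $g$ prescribed on the boundary of a bounded domain $\Omega\subset\R^n$, $n\ge2$,
\begin{equation}\tag{CE}\label{CE}
u(x)=\sup\{L(x)\mid L\text{ affine},\ L\le g\text{ on }\partial\Omega\}.
\end{equation}
Oberman and Silvestre~\cite{OS} studied $u$ as the viscosity solution of the Dirichlet problem for $\lambda_1[u]=0$, where $\lambda_1$ is the least eigenvalue of the Hessian. Their main theorem is the estimate
\[
\norm{u}_{C^{1,\alpha}(B_{1/2})}\le C\norm{g}_{C^{1,\alpha}(\partial B_1)},\qquad 0<\alpha\le1 .
\]
Even polynomial data can make $D^2u$ jump across a hypersurface, so this estimate has no analogue in $C^2$. We show that, up to an arbitrarily small loss, such a jump is the worst singularity which smooth data can produce.

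\subsubsection*{Admissible domains}
Let $\T$ be the set of points of $\Omega$ which lie in the convex hull of boundary points having a common tangent hyperplane. The $C^{1,\alpha}$ estimate holds on compact subsets of $\Omega\setminus\T$, and it fails at each point of $\T$ (Theorem~\ref{thm:holder}). The set $\T$ is empty for convex domains, and also for some others, such as a spherical shell. On a nonconvex domain we take~\eqref{CE} as the definition of $u$.

\subsubsection*{Interior regularity}
The main result, Theorem~\ref{thm:main}, continues the estimate to $C^{k,\alpha}$ data. For smooth $\partial\Omega$ and $g$ it gives
\[
u\in W^{s,p}_{\rm loc}(\Omega\setminus\T)\qquad\text{for all }1\le p<\infty,\quad s<2+\frac1p,
\]
and shows that $u$ has Taylor expansions of all orders outside a set of dimension at most $n-1$. Neither bound can be improved. On uniformly convex domains the Sobolev regularity holds up to the boundary. No nondegeneracy or genericity of $g$ is assumed.

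\subsubsection*{Bounded variation of the Hessian}
The natural endpoint statement is $D^2u\in BV_{\rm loc}$. On convex planar domains it holds for $C^{2,1}$ data, and for $C^{2,\alpha}$ data we obtain the sharp range $s<2+\min(\alpha,1/p)$ (Theorem~\ref{thm:plane}). In every dimension $n\ge3$ it is false, even for $C^\infty$ data on the sphere (Example~\ref{ex:bv}).

\subsubsection*{Data of finite smoothness}
Theorem~\ref{thm:main} gives more than two derivatives once $k+\alpha>2(n^2-1)$. A threshold growing with $n$ is unavoidable: if $2<k+\alpha<n-1$, there may be no gain at all (Example~\ref{ex:whitney}). For $n\ge3$ we determine neither the exact threshold nor the best exponent for finite $k$.

\subsection{The Convex Envelope}
For a compact set $\Gamma\subset\R^{n}\times\R$ put
\[
u_\Gamma(x)=\inf\{z\mid (x,z)\in\conv\Gamma\}.
\]
This convex function is finite exactly on the projection of $\conv\Gamma$. Let $x$ be an interior point of that projection and $L$ a supporting plane at $x$. Then $\Gamma$ lies above the graph of $L$, and Carath\'eodory's theorem gives
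\begin{equation}\label{car}
x=\sum_{i=1}^j\lambda_iy_i,\qquad \lambda_i>0,\quad \sum\lambda_i=1,\quad (y_i,L(y_i))\in\Gamma,
\end{equation}
with $y_1,\dots,y_j$ affinely independent. We have $u_\Gamma=L$ on the simplex they span. In particular, if $j=n+1$ then $u_\Gamma$ is affine near $x$. When $\Gamma$ is the graph of $g$, $u_\Gamma$ is the function~\eqref{CE}.

Throughout, $\partial\Omega$ is a compact $C^{k,\alpha}$ hypersurface and $g\in C^{k,\alpha}(\partial\Omega)$, with $k\ge1$ and $0<\alpha\le1$. We write
\[
m=k+\alpha,\qquad N=n^2-1 .
\]
Since~\eqref{CE} is positively homogeneous in $g$, we assume $\norm{g}_{C^{k,\alpha}}\le1$ when proving estimates. Then $|u|\le1$, and supporting planes at $x$ have slope at most $2/\dist(x,\partial\Omega)$. The constants $c,C>0$ in the estimates may depend on $\Omega$, on a compact set $K$ and on the exponents, but not on $g$.

\subsection{Related results}
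The closest work is that of De Philippis and Figalli~\cite{DF}. They treat envelopes of functions defined on $\overline\Omega$, and prove sharp interior $C^{1,\alpha}$ estimates on convex $C^{1,\alpha}$ domains. For convex $\Omega$ the first part of Theorem~\ref{thm:holder} is thus essentially known. Interior $C^{1,1}$ bounds go back to Trudinger and Urbas~\cite{TU}. Estimates up to the boundary are in~\cite{CNS,DF,CTW,HLZ}. All of these stop at or below $C^{1,1}$.

Higher smoothness is known under nondegeneracy assumptions on the data~\cite{LW}, and the singularities of generic convex hulls have been classified in low dimensions~\cite{Sedykh,Bog}. We know of no earlier estimate above two derivatives for arbitrary smooth data. For the classical obstacle problem, bounded variation of the Laplacian is due to Brezis and Kinderlehrer~\cite{BK}.

Two ideas are borrowed. Replacing a smooth object by Taylor polynomials on small cubes, and then counting semialgebraic pieces, is Yomdin's method~\cite{Yomdin,YC}. Example~\ref{ex:whitney} adapts Whitney's construction of a function with many critical values~\cite{Wh35}.

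\section{Geometry of the Contact Set}
A corner of $u$ forces a hyperplane to be tangent to $\partial\Omega$ at all the contact points in~\eqref{car}. We now make this quantitative.

\begin{defn}
A point $x\in\Omega$ belongs to $\T$ if it is a convex combination of points of $\partial\Omega$ which all have the same affine tangent hyperplane.
\end{defn}

By Carath\'eodory's theorem and compactness, $\T$ is relatively closed in $\Omega$. It is empty when $\Omega$ is convex, since tangent hyperplanes then miss $\Omega$. It is nonempty for a disc with two circular holes.

\subsection{Statement and Proof of the Theorem}

\begin{thm}\label{thm:holder}
Let $\partial\Omega$ be of class $C^{1,\alpha}$.
\begin{enumerate}
\item If $g\in C^{1,\alpha}(\partial\Omega)$ and $K\subset\Omega\setminus\T$ is compact, then
$\norm{u}_{C^{1,\alpha}(K)}\le C\norm{g}_{C^{1,\alpha}(\partial\Omega)}$.
\item If $x\in\T$, there is $g\in C^{1,\alpha}(\partial\Omega)$ for which $u$ is not differentiable at $x$. When $\alpha=1$ it can be taken to be a polynomial.
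\end{enumerate}
\end{thm}

\begin{proof}
(1) As in~\cite{OS}, we compare two supporting planes. Let $L,L'$ support $u$ at $x,x'\in K$, and put $A=L'-L$ and $\xi=\nabla A$. Then $|\xi|\le C$ and $A(x')\ge0$. Write $x$ as in~\eqref{car}, and let $\xi_i$ be the component of $\xi$ tangent to $\partial\Omega$ at $y_i$.

On $\partial\Omega$ the function $g-L$ is nonnegative and vanishes at $y_i$. Hence
\[
A(y)\le g(y)-L(y)\le C|y-y_i|^{1+\alpha}\qquad\text{for }y\in\partial\Omega .
\]
Moving along $\partial\Omega$ from $y_i$ in the direction $\xi_i$, we get $A(y_i)+t|\xi_i|\le Ct^{1+\alpha}$ for $0\le t\le c$. Taking $t$ to be a small multiple of $|\xi_i|^{1/\alpha}$ gives
\[
-A(y_i)\ge c|\xi_i|^{1+1/\alpha}.
\]
Thus $-A(x)=\sum\lambda_i|A(y_i)|$. Since $\xi\cdot(y_i-x)=A(y_i)-A(x)$, it follows that
\begin{equation}\label{key}
\sum\lambda_i\left(|\xi_i|^{1+1/\alpha}+|\xi\cdot(y_i-x)|\right)\le -CA(x)\le C|\xi|\,|x-x'| .
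\end{equation}

Regard the left side as a function of a unit vector $\xi$, of $n+1$ boundary points $y_i$, and of convex weights $\lambda_i\ge0$, subject to $x=\sum\lambda_iy_i\in K$. It is continuous on a compact set. It vanishes only if the hyperplane through $x$ normal to $\xi$ is tangent at each $y_i$ of positive weight, which would put $x$ in $\T$. So it has a positive minimum.

For $|\xi|\le C$ the left side of~\eqref{key} is therefore at least $c|\xi|^{1+1/\alpha}$, and $|\xi|\le C|x-x'|^\alpha$. The case $x=x'$ shows that the supporting plane is unique, and the estimate follows.

(2) Let $x$ be a convex combination of distinct points $y_i$ with common tangent hyperplane $\{A=0\}$. On $\partial\Omega$ we have $|A(y)|\le C|y-y_i|^{1+\alpha}$ for each $i$. So for large $M$ the function $g(y)=M\prod_i|y-y_i|^{1+\alpha}$ lies above $|A|$ there. Then $u\ge|A|$ and $u(x)=0=A(x)$, so both $A$ and $-A$ support $u$ at $x$.
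\end{proof}

\section{Semialgebraic Approximation of the Envelope}
We approximate $u$ by an envelope whose singularities lie on a controlled number of algebraic hypersurfaces.

\subsection{Semialgebraic sets}
A set has \emph{complexity} at most $b$ if it is a Boolean combination of at most $b$ polynomial inequalities of degree at most $b$. The complexity of a function is that of its graph. We use three standard facts. For the first two see~\cite{BCR}, and for the third see~\cite{Wongkew}.
\begin{itemize}
\item[(S1)] A set defined by a fixed first order formula from sets of bounded complexity has bounded complexity (Tarski--Seidenberg).
\item[(S2)] A semialgebraic function is smooth on an open set whose complement in its domain has empty interior. The boundary of a semialgebraic set has empty interior. A set of bounded complexity with empty interior lies in the zero set of a nonzero polynomial of bounded degree.
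\item[(S3)] If $Z\subset\R^n$ is the zero set of a nonzero polynomial of degree at most $b$, then $|\{x\in B_R\mid\dist(x,Z)<t\}|\le C(n,b,R)\,t$ for all $t>0$.
\end{itemize}

\subsection{The approximation}
Fix an integer $l\ge3$ and put
\[
E(x,r)=\inf_{\deg P<l}\ \sup_{B_r(x)\cap\Omega}|u-P| ,
\]
the infimum being over polynomials. Given a compact set $K\subset\Omega$, choose $0<d<1$ so that the closed $d$-neighborhood $K'$ of $K$ lies in $\Omega$. If $K$ misses $\T$, we require that $K'$ does too.

\begin{prop}\label{prop}
For each $\e\in(0,1)$ there is a closed set $\Sigma\subset\R^n$ with
\begin{equation}\label{tube}
|\{x\in K'\mid\dist(x,\Sigma)<t\}|\le C\e^{-N}t\qquad\text{for all }t>0,
\end{equation}
such that, with $\rho(x)=\min(d,\dist(x,\Sigma))$,
\begin{equation}\label{local}
E(x,r)\le C\e^m+Cr^\gamma\min\left(1,\frac r{\rho(x)}\right)^{l-\gamma}\qquad\text{for }x\in K,\ 0<r\le d .
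\end{equation}
This holds with $\gamma=1$. If $m\ge2$ and $K\cap\T=\emptyset$, it also holds with $\gamma=2$.
\end{prop}

\begin{proof}
Since $E\le1$, we may assume that $\e$ is small.

\subsubsection*{Polynomial patches}
The graph $\Gamma$ of $g$ is a finite union of images of $[0,1]^{n-1}$ under maps with bounded $C^{k,\alpha}$ norm. Divide the cube into subcubes of side comparable to $\e$. On each subcube, replace each map by a Taylor polynomial of degree $k$. The images are at most $C\e^{1-n}$ compact sets $\Gamma_a$ of bounded complexity. Their union $\tilde\Gamma$ is within Hausdorff distance $C\e^m$ of $\Gamma$. Put $\tilde u=u_{\tilde\Gamma}$.

The projections of $\conv\Gamma$ and $\conv\tilde\Gamma$ are convex sets within distance $C\e^m$ of each other. So $|\tilde u|\le2$ on a fixed neighborhood of $K'$, and the supporting planes of both $u$ and $\tilde u$ at points of $K'$ have slope at most $C$. If one of $\Gamma,\tilde\Gamma$ lies above such a plane $L$, the other lies above $L-C\e^m$. Therefore
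\begin{equation}\label{close}
|u-\tilde u|\le C\e^m\qquad\text{on }K'.
\end{equation}

\subsubsection*{The singular set}
Fix a finite set $\mathcal D$ of unit vectors $e$ for which the tensors $e^{\otimes l}$ span the symmetric $l$-tensors. For each $n$-tuple of indices $I=(a_1,\dots,a_n)$, let
\[
u_I=u_{\Gamma_{a_1}\cup\dots\cup\Gamma_{a_n}}\ge\tilde u .
\]
Let $U_I$ be the open set of points near which $u_I$ is finite and $C^{l+1}$. For $e\in\mathcal D$ and each further index $b$, define
\begin{align*}
U_{I,e}&=\{x\in U_I\mid\partial_e^{l+1}u_I(x)>0\},\\
V_{I,b}&=\{x\in U_I\mid\Gamma_b\text{ lies on or above the tangent plane of $u_I$ at }x\}.
\end{align*}
By Carath\'eodory's theorem and (S1), all of these have bounded complexity. By (S2), each of the sets
\[
\{u_I<\infty\}\setminus U_I,\qquad\partial U_{I,e},\qquad\partial V_{I,b}
\]
lies in the zero set of a nonzero polynomial of bounded degree. Let $\Sigma$ be the union of these zero sets. There are at most $C(\e^{1-n})^{n+1}=C\e^{-N}$ of them, so~\eqref{tube} follows from (S3).

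\subsubsection*{Away from the singular set}
Let $B\subset K'$ be an open ball which misses $\Sigma$. We claim that $\tilde u\in C^{l+1}(B)$, and that for each $e\in\mathcal D$ the derivative $\partial_e^{l+1}\tilde u$ does not change sign in $B$.

This is clear if $\tilde u$ is affine near every point of $B$. Otherwise, at some $x_0\in B$ the representation~\eqref{car} for $\tilde u$ uses at most $n$ points. Then $\tilde u(x_0)=u_I(x_0)$ for some $I$, and $x_0\in U_I$ because $x_0\notin\Sigma$. A supporting plane of $\tilde u$ at $x_0$ touches $u_I$ from below, so it is the tangent plane of $u_I$. Hence $x_0\in V_{I,b}$ for every $b$.

Since $B$ is connected and misses $\partial V_{I,b}$, we have $B\subset V_{I,b}$ for every $b$. So at each point of $B$ the tangent plane of $u_I$ lies below all of $\tilde\Gamma$. This gives $u_I\le\tilde u$, and hence $\tilde u=u_I$, in $B$. Finally $B$ misses $\partial U_{I,e}$, so it is contained in $U_{I,e}$ or disjoint from it. The claim follows.

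\subsubsection*{Conclude}
Let $x\in K$ and $R=\rho(x)$, and let $L$ support $u$ at $x$. We have
\[
|u(y)-L(y)|\le C|y-x|^\gamma\qquad\text{in }B_d(x),
\]
by the Lipschitz bound if $\gamma=1$ and by Theorem~\ref{thm:holder} if $\gamma=2$. This proves~\eqref{local} for $r\ge R/2$.

Suppose $r<R/2$. For $y\in B_{R/2}(x)$ and $e\in\mathcal D$, consider $\phi(t)=(\tilde u-L)(y+te)$ on $|t|\le R/2$. By the claim, $\phi^{(l)}$ is monotone. So $\phi^{(l)}(0)$ lies between the forward and backward difference quotients of order $l$ and step $R/(2l)$, which are averages of $\phi^{(l)}$ on the two sides of $0$. With~\eqref{close} this gives
\[
|D^l\tilde u|\le CR^{-l}(R^\gamma+\e^m)\qquad\text{in }B_{R/2}(x).
\]
Taking for $P$ the Taylor polynomial of $\tilde u$ at $x$ yields~\eqref{local}.
\end{proof}

\section{Regularity beyond $C^{1,1}$}
Three examples first mark the limits of what can be proved.

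\subsection{Examples showing optimality}
Here $\Omega=B_1$. Write $x=(x',t)$, and describe a boundary point $(\sqrt{1-t^2}\,\theta,t)$ by $\theta\in S^{n-2}$ and $t\in[-1,1]$.

\begin{lemma}\label{lem:1d}
Let $w$ be continuous on $[-1,1]$, with convex envelope $W$, and suppose $W=w$ at $t=\pm\frac12$. Assume that $g(\theta,t)\ge w(t)$. Assume also that for $|t|\le\frac12$ the convex hull of $\{\theta\mid g(\theta,t)=w(t)\}$ contains the ball $\{|x'|<c\}$. Then $u(x',t)=W(t)$ for $|x'|<c/2$ and $|t|<\frac12$.
\end{lemma}

\begin{proof}
The function $W(t)$ is convex and below $g$, so $u\ge W$. For $|x'|<c/2$ and $|t|\le\frac12$, convexity in the horizontal slice gives $u(x',t)\le w(t)$. Where $W<w$, the function $W$ is affine between two points of $[-\frac12,\frac12]$ at which $W=w$. Convexity in $t$ then gives $u\le W$.
\end{proof}

\begin{example}[A jump]\label{ex:jump}
Take $g=w=(t^2-\frac1{16})^2$, in any dimension. Then $W=0$ for $|t|\le\frac14$ and $W=w$ elsewhere, so $W''$ jumps by $\frac12$ at $t=\frac14$. Hence $u\notin W^{2+1/p,p}_{\rm loc}$ for every $1\le p<\infty$, and $u$ has no second order expansion on a set of dimension $n-1$.
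\end{example}

\begin{example}[Unbounded variation]\label{ex:bv}
Let $n\ge3$. A regular simplex inscribed in $S^{n-2}$ has no vertex in common with its reflection in the origin. So there is a smooth $\chi:S^{n-2}\to[-1,1]$ equal to $1$ at the vertices of one and to $-1$ at those of the other.

Take a Cantor set $Z\subset[-\frac14,\frac14]$ of positive measure, with gaps $(t_j-3r_j,t_j+3r_j)$. Take $\varphi\in C_c^\infty(-1,1)$ with $|\varphi|\le1$ and $\varphi(0)=0\ne\varphi'(0)$. Put
\[
g=t^2+\chi(\theta)\eta(t),\qquad \eta(t)=\sum_jc_j\,\varphi\Big(\frac{t-t_j}{r_j}\Big),\qquad w=t^2-|\eta|,
\]
where $0<c_j\le r_j^2$ are so small that $\eta\in C^\infty$.

If $|t_0-t_j|\ge2r_j$ for all $j$, then $|\eta(t)|\le(t-t_0)^2$ for all $t$. The tangent line to $t^2$ at $t_0$ then lies below $w$, so $W(t_0)=w(t_0)=t_0^2$. In particular Lemma~\ref{lem:1d} applies, and $W''=2$ on $(t_j+2r_j,t_j+3r_j)$. At $t_j$ the function $w$ has a concave corner, so $W(t_j)<w(t_j)$ and $W''=0$ near $t_j$.

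Thus $g\in C^\infty$ but $D^2u\notin BV_{\rm loc}$. Moreover, the set of points having no neighborhood in which $u$ is $C^2$ contains $\{|x'|<c/2\}\times Z$, and so has positive measure.
\end{example}

\begin{example}[No gain]\label{ex:whitney}
Let $2<m<n-1$. We construct $g\in C^{k,\alpha}$ such that $u\notin W^{s,1}_{\rm loc}$ for every $s>2$.

Choose an integer $b\ge4$ with $b^{n-2}>(2b)^{m-1}$, and put $q=1/(2b)$ and $\tau=b^{2-n}$. Then $\tau<q^{m-1}$ and $\tau\le q/2$. Generation $0$ consists of the cube $[0,1]^{n-2}$, with label $0$. Given a cube $Q$ of generation $j$ with label $t_Q$, split it into $b^{n-2}$ equal cubes and shrink each about its center by the factor $\frac12$. These children of $Q$ receive the labels $t_Q+i\tau^{j+1}$, $0\le i<b^{n-2}$. So the cubes of generation $j$ have side $q^j$, and their labels fill $\tau^j\Z\cap[0,1)$.

For $Q$ of generation $j\ge1$, take a cutoff $0\le\chi_Q\le1$ equal to $1$ on $Q\times\{|t-t_Q|\le q^j\}$, supported in the interior of the doubled box, with $|D^i\chi_Q|\le C_iq^{-ij}$. The cutoffs of one generation have disjoint supports, and $\chi_Q=1$ on the supports of the cutoffs of its children. Define $\psi_0=t^2$ and
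\[
\psi_{j+1}=\Big(1-\sum\chi_{Q'}\Big)\psi_j+\sum\chi_{Q'}\,(t-t_{Q'})^2,
\]
where the sums run over generation $j+1$. On the support of $\chi_{Q'}$, with $Q$ the parent of $Q'$,
\[
\psi_{j+1}-\psi_j=\chi_{Q'}\,(t_Q-t_{Q'})(2t-t_Q-t_{Q'}).
\]
The derivatives of order $i$ of this function are bounded by $C_i\tau^jq^{j(1-i)}$. So its $C^{k,\alpha}$ norm is at most $C(\tau q^{1-m})^j$, which is summable. Hence the $\psi_J$ are bounded in $C^{k,\alpha}$ for $|t|\le1$.

At each point, $\psi_J$ is a convex combination of the numbers $(t-t_Q)^2$ with $t_Q\in\tau^J\Z$. Therefore $\psi_J\ge\dist(t,\tau^J\Z)^2$. For $0\le t\le\frac12$, equality holds on the cube of generation $J$ whose label is nearest to $t$.

The function $\psi_J$ equals $t^2$ near the boundary of the unit cube. Copy it into $n$ fixed small caps about the vertices of a regular simplex in $S^{n-2}$, and extend it by $t^2$. Call the result $\Psi_J(\theta,t)$. Choose smooth $\zeta_i(t)\ge0$ with disjoint supports in $(0,\frac14)$ and $\sum\norm{\zeta_i}_{C^{k+1}}<\infty$, such that $\zeta_i$ equals a constant $a_i\in(0,1)$ on an interval $I_i$. For any integers $J_i$, with $T_i=\tau^{J_i}$, the functions
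\[
g=t^2+\sum_i\zeta_i(t)\Psi_{J_i}(\theta,t)\in C^{k,\alpha},\qquad w=t^2+\sum_i\zeta_i(t)\dist(t,T_i\Z)^2
\]
satisfy the hypotheses of Lemma~\ref{lem:1d}.

Since $t^2\le W\le w$, we have $W=w$ on $T_i\Z\cap I_i$. Between two consecutive such points, $w$ is the minimum of two parabolas. There $W''=0$ on a central interval of length $a_iT_i/(1+a_i)<T_i/2$, and $W''=2(1+a_i)$ on the rest. For large $J_i$ it follows that
\[
\int_{I_i}|W''(t+T_i/2)-W''(t)|\,dt\ge a_i|I_i|\ge T_i^{1/i}.
\]
So the $L^1$ modulus of continuity of $W''$ is not $O(h^\sigma)$ for any $\sigma>0$, as required.
\end{example}

\subsection{The regularity theorem}
Write $\Delta_hu(x)=u(x+h)-u(x)$. For $\beta>1$, let $S_\beta$ be the set of $x\in\Omega$ for which there is no polynomial $P$ with $u(y)-P(y)=O(|y-x|^\beta)$ as $y\to x$.

\begin{thm}\label{thm:main}
Let $\partial\Omega$ and $g$ be of class $C^{k,\alpha}$, and recall that $m=k+\alpha$ and $N=n^2-1$.
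\begin{enumerate}
\item Suppose $m>2N$. Let $K\subset\Omega\setminus\T$ be compact, $0<p<\infty$, and $l>2+1/p$ an integer. Then for $|h|\le c$,
\[
\norm{\Delta_h^lu}_{L^p(K)}\le C\norm{g}_{C^{k,\alpha}(\partial\Omega)}|h|^{s_0},\qquad s_0=2+\frac{m-2N}{mp+N}.
\]
In particular, $u\in W^{s,p}_{\rm loc}(\Omega\setminus\T)$ whenever $p\ge1$ and $s<s_0$.
\item For every $\beta>1$, the Hausdorff dimension of $S_\beta$ is at most $n-1+N\beta/m$.
\end{enumerate}
\end{thm}

\begin{proof}
Both parts come from choosing $\e$ in Proposition~\ref{prop} as a power of $r$.

\subsubsection*{The integral estimate}
Let $r=l|h|\le d$. Since $\Delta_h^l$ annihilates polynomials of degree less than $l$, we have $|\Delta_h^lu(x)|\le2^lE(x,r)$. By~\eqref{tube}, $|\{x\in K\mid\rho(x)<t\}|\le C\e^{-N}t$ for all $t>0$. As $(l-2)p>1$, summing over the dyadic values of $\rho/r$ gives
\[
\int_K\min(1,r/\rho)^{(l-2)p}\,dx\le C\e^{-N}r .
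\]
Now~\eqref{local} with $\gamma=2$ yields
\[
\int_K|\Delta_h^lu|^p\,dx\le C\e^{mp}+C\e^{-N}r^{2p+1}.
\]
Choose $\e^{mp+N}=r^{2p+1}$. Both terms are then $Cr^{s_0p}$. For $p\ge1$ this places $u$ locally in the Besov space $B^{s_0}_{p,\infty}$, which embeds in $W^{s,p}$ for $s<s_0$.

\subsubsection*{Taylor expansions}
The sets $S_\beta$ increase with $\beta$, so we may assume that $\beta$ is not an integer. Fix a compact $K\subset\Omega$ and $\sigma\in(0,1)$, and take $l$ so large that $1+(1-\sigma)(l-1)\ge\beta$. Put $r_j=2^{-j}$. Let $\Sigma_j$ be the set given by Proposition~\ref{prop} for $\e=r_j^{\beta/m}$, and let
\[
G_j=\{x\in K\mid\dist(x,\Sigma_j)<r_j^\sigma\}.
\]

Suppose $x\in K$ lies in only finitely many $G_j$. By~\eqref{local} with $\gamma=1$, for large $j$ there are polynomials $P_j$ of degree less than $l$ with $|u-P_j|\le Cr_j^\beta$ in $B_{r_j}(x)$. The coefficients of order $i$ of $P_{j+1}-P_j$, expanded about $x$, are therefore $O(r_j^{\beta-i})$. For $i<\beta$ the coefficients of $P_j$ converge, with error $O(r_j^{\beta-i})$. For $i>\beta$ they are themselves $O(r_j^{\beta-i})$. The polynomial $P$ formed from the limits thus satisfies $|u-P|=O(r_j^\beta)$ in $B_{r_j}(x)$, and $x\notin S_\beta$.

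\subsubsection*{Conclude}
We have shown that $S_\beta\cap K\subset\limsup G_j$. Apply~\eqref{tube} with $t=2r_j^\sigma$ to the disjoint balls about a maximal $r_j^\sigma$-separated subset of $G_j$. This shows that, for large $j$, the set $G_j$ is covered by $Cr_j^{-N\beta/m}r_j^{\sigma(1-n)}$ balls of radius $r_j^\sigma$. Hence $\limsup G_j$ has dimension at most $n-1+N\beta/(m\sigma)$. Let $\sigma\to1$ and exhaust $\Omega$ by compact sets.
\end{proof}

\subsection{Consequences for smooth data}

\begin{cor}
Let $\partial\Omega$ and $g$ be $C^\infty$, and let $1\le p<\infty$ and $s<2+1/p$.
\begin{enumerate}
\item $u\in W^{s,p}_{\rm loc}(\Omega\setminus\T)$.
\item Outside a set of Hausdorff dimension at most $n-1$, $u$ has Taylor expansions of all orders.
\item For each $\delta>0$ there is $v\in C^\infty(\R^n)$ with $|\{x\in\Omega\mid u\ne v\}|<\delta$.
\item If $\Omega$ is uniformly convex, then $u\in W^{s,p}(\Omega)$.
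\end{enumerate}
\end{cor}

By Example~\ref{ex:jump}, the range of $s$ and the dimension $n-1$ are optimal. By Example~\ref{ex:bv}, for $n\ge3$ one cannot replace (2) by smoothness on an open set of full measure.

\begin{proof}
For (1) and (2), let $m\to\infty$ in Theorem~\ref{thm:main} and take the union of the $S_\beta$ over integers $\beta$.

(3) Take a compact $K$ with $|\Omega\setminus K|<\delta/2$. Let $F_{j,M}$ be the set of $x\in K$ for which some polynomial $P_x$ of degree at most $j$, with coefficients bounded by $M$, satisfies $|u(y)-P_x(y)|\le M|y-x|^{j+1}$ in $B_d(x)$. These sets are closed, and by (2) they fill almost all of $K$ as $M\to\infty$. So we can choose $M_j$ such that $F=\bigcap_jF_{j,M_j}$ has $|K\setminus F|<\delta/2$.

For nearby $x,x'\in F$ and each $j$, we have $|P_x-P_{x'}|\le C_j|x-x'|^{j+1}$ in $B_{|x-x'|}(x)$. Hence $|D^i(P_x-P_{x'})(x)|\le C_j|x-x'|^{j+1-i}$ for $i\le j$. These are the hypotheses of Whitney's extension theorem~\cite{Wh34}, which provides $v\in C^\infty$ equal to $u$ on $F$.

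(4) For a uniformly convex $C^{3,1}$ domain and $C^{3,1}$ data, $u\in C^{1,1}(\overline\Omega)$ by~\cite{CNS}. For small $r$, construct $\tilde u$ and $\Sigma$ as in Proposition~\ref{prop} with $\e^m=r^4$, and now put
\[
\rho(x)=\min\left(\tfrac12\dist(x,\partial\Omega),\dist(x,\Sigma)\right).
\]
Again $|\{\rho<t\}|\le C\e^{-N}t$. If $r\ge\rho(x)/2$, then $E(x,r)\le Cr^2$ by the global $C^{1,1}$ bound. Otherwise $B_{\rho(x)}(x)$ stays at distance at least $2r$ from $\partial\Omega$. The slopes in the proof of~\eqref{close} are then at most $C/r$, so $|u-\tilde u|\le Cr^3$ in this ball.

Thus~\eqref{local} holds throughout $\Omega$, with $\gamma=2$ and with $r^3$ in place of $\e^m$. Taking $l=4$ and integrating as before,
\[
\norm{\Delta_h^4u}_{L^p(\{x\,\mid\,x,\,x+4h\in\Omega\})}\le C|h|^{2+1/p-4N/(mp)} .
\]
On a Lipschitz domain such differences characterize the Besov spaces~\cite{DS}. Since $m$ is arbitrary, (4) follows.
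\end{proof}

\section{The Hessian in two dimensions}
In the plane the contact segments cannot cross. This leads to the endpoint estimate, with no loss from finite smoothness.

\begin{thm}\label{thm:plane}
Let $\Omega\subset\R^2$ be convex, and let $\partial\Omega$ and $g$ be of class $C^{2,\alpha}$. For compact $K\subset\Omega$ and $|h|\le c$,
\[
\norm{\Delta_hD^2u}_{L^{1/\alpha}(K)}\le C\norm{g}_{C^{2,\alpha}(\partial\Omega)}|h|^\alpha .
\]
Consequently $u\in W^{s,p}_{\rm loc}(\Omega)$ for $1\le p<\infty$ and $s<2+\min(\alpha,1/p)$. If $\alpha=1$, then $D^2u\in BV_{\rm loc}(\Omega)$.
\end{thm}

The range of $s$ is sharp. The bound $2+1/p$ comes from Example~\ref{ex:jump}. For $\alpha<1$, take the convex function $u=f(x_2)$ on the disc with $f''(t)=C+\sum_j2^{-j\alpha}\cos2^jt$. It is the envelope of its $C^{2,\alpha}$ boundary values, and it lies in no $W^{2+\alpha,p}_{\rm loc}$.

\begin{proof}
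By Theorem~\ref{thm:holder}, $u\in C^{1,1}_{\rm loc}(\Omega)$. Let $L_x$ be its tangent plane at $x$. Fix a compact convex set $K'\subset\Omega$ containing a neighborhood of $K$.

\subsubsection*{Chords}
Let $F$ be the relatively closed set of points of $\Omega$ near which $u$ is not affine. By~\eqref{car}, each $x\in F$ lies on a chord $(a,b)$ of $\Omega$ with $g=L_x$ at both ends. Write $x=\lambda a+\mu b$ with $\lambda+\mu=1$, and let $\nu$ be a unit normal to the chord.

The whole chord lies in $F$. Indeed, if $u$ were affine near one of its points, convexity would give $u=L_x$ near all of them. Two such chords cannot cross in $\Omega$, since they would share a tangent plane, and $u$ would be affine on the quadrilateral they span.

It follows that the chords through $x,x'\in F\cap K'$ make an angle of at most $C|x-x'|$. By convexity of $\Omega$, lines through $K'$ meet $\partial\Omega$ at angles bounded below. So for $|x-x'|\le c$ we can label the endpoints so that
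\begin{equation}\label{ends}
|a-a'|+|b-b'|\le C|x-x'| .
\end{equation}
Also $\lambda,\mu\ge c$.

\subsubsection*{A formula for the Hessian}
Let $\psi_x=g-L_x\ge0$, viewed as a function of arclength on $\partial\Omega$, and let $\tau_a$ be the unit tangent at $a$. Define
\[
\kappa_a=\frac{\psi_x''(a)}{(\tau_a\cdot\nu)^2},\qquad
\kappa_b=\frac{\psi_x''(b)}{(\tau_b\cdot\nu)^2},\qquad
M(x)=\frac{\kappa_a\kappa_b}{\lambda\kappa_b+\mu\kappa_a}\,\nu\otimes\nu,
\]
with $M=0$ if $\kappa_a=\kappa_b=0$. This is the classical expression for the Hessian of a developable graph. We check that $D^2u=M$ almost everywhere in $F$.

Let $x$ be a density point of $F$ at which $\nabla u$ is differentiable. As $\nabla u$ is constant on the chord, $D^2u(x)=\kappa\,\nu\otimes\nu$ for some $\kappa$. By density and~\eqref{ends}, there are chords $(a',b')$ through points $x'=x+t\nu$ with $t\to0$, $t\neq0$. Put $t_a=(a'-a)\cdot\nu$ and $t_b=(b'-b)\cdot\nu$. Both are $O(t)$, and
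\[
t=\lambda t_a+\mu t_b+o(t).
\]
Since $\psi_{x'}'(a')=0$, we have $\psi_x'(a')=(\nabla u(x')-\nabla u(x))\cdot\tau_{a'}$. Expanding both sides, and using $\psi_x'(a)=0$, gives $\kappa_at_a=\kappa t+o(t)$. Likewise $\kappa_bt_b=\kappa t+o(t)$. These three relations imply $\kappa_a\kappa_b=\kappa(\lambda\kappa_b+\mu\kappa_a)$, and $\kappa=0$ if $\kappa_a=0$. So $D^2u(x)=M(x)$.

\subsubsection*{Size of the jumps}
For $\lambda,\mu\ge c$ and bounded $\kappa_a,\kappa_b\ge0$, the quotient in $M$ is a Lipschitz function of $(\kappa_a,\kappa_b,\lambda)$, and it is at most $C\min(\kappa_a,\kappa_b)$. By~\eqref{ends} and the $C^{1,1}$ bound,
\begin{equation}\label{Mholder}
|M(x)-M(x')|\le C|x-x'|^\alpha\qquad\text{for }x,x'\in F\cap K'.
\end{equation}

Suppose next that $x\ne x'$ lie in $F\cap K'$ and that the open segment between them misses $F$. We claim that
\begin{equation}\label{Mjump}
|M(x)|\le C|x-x'|^\alpha .
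\end{equation}
We may assume $|x-x'|\le c$. The gradient is constant along the segment, so $L_x=L_{x'}$. The two chords are different, say $a\ne a'$. Then $\psi_x'$ vanishes at both $a$ and $a'$, so $\psi_x''$ vanishes within distance $C|x-x'|$ of $a$. Hence $\kappa_a\le C|x-x'|^\alpha$, which proves~\eqref{Mjump}.

\subsubsection*{Conclude}
Let $H=M$ on $F$ and $H=0$ elsewhere, so that $H=D^2u$ almost everywhere. Let $J$ be the intersection of $K'$ with a line parallel to $h$, and let $J_i$ be the components of $J\setminus F$. Let $w_i$ be the length of $J_i$, except that $w_i=1$ if $J_i$ contains an endpoint of $J$. Then $\sum w_i\le C$. By~\eqref{Mjump}, $|M|\le Cw_i^\alpha$ at each endpoint of $J_i$ which lies in $F$.

Take $x,x+h\in J$. By~\eqref{Mholder}, $|\Delta_hH(x)|\le C|h|^\alpha$ unless exactly one of the two points is in $F$. In that case the other is in some $J_i$, and an endpoint of $J_i$ lies between them. Then $|\Delta_hH(x)|\le C|h|^\alpha+Cw_i^\alpha$. For each $i$ this case occurs on a set of $x$ of length at most $4|h|$. Therefore
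\[
\int_{J\cap(J-h)}|\Delta_hH|^{1/\alpha}\le C|h|+C|h|\sum_iw_i\le C|h| .
\]
Integrating over the lines proves the estimate. Since $D^2u$ is locally bounded, it follows that $\norm{\Delta_hD^2u}_{L^p(K)}\le C|h|^{\min(\alpha,1/p)}$ for $1\le p<\infty$. This gives the remaining assertions.
\end{proof}

\end{document}
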